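\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,latexsym,hyperref,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmintro}{Theorem}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}
\newcommand{\mh}{\mathbb}
\newcommand{\mr}{\mathrm}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\epsilon}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ch}{\mathrm{ch}\,}
\newcommand{\sft}[1]{\langle #1 \rangle}
\newcommand{\wig}{{\textstyle\bigwedge}}

\begin{document}

\title[Arthur's formula and non-tempered representations]
{Arthur's formula and extensions of non-tempered representations}
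\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi,\pi'$ be irreducible representations of an affine Hecke algebra with positive
parameters, or of a reductive $p$-adic group. When one of them is tempered and the other is
arbitrary, we express all the groups $\Ext^n(\pi,\pi')$ in terms of analytic R-groups and
Kazhdan--Lusztig polynomials. At the central character of a discrete series representation
neither needs to be tempered: there the Ext-algebra is Koszul, and no cancellation occurs in
the Euler--Poincar\'e pairing.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $\mc G$ be a connected reductive group over a non-archimedean local field of any
characteristic, and let $\mc H$ be an affine Hecke algebra with arbitrary positive parameters.
We write $\mc C$ for either the category of smooth complex $\mc G$-representations or the
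category of $\mc H$-modules. For $\mc G$ the term ``central character'' will mean cuspidal
support, and ``discrete series'' will mean square-integrable, which forces the centre to be
compact. Objects of finite length in $\mc C$ have an Euler--Poincar\'e pairing
\[
EP(\pi,\pi') = \sum\nolimits_{n \geq 0} (-1)^n \dim \Ext^n (\pi,\pi') .
\]

For tempered representations these Ext-groups are known. Let $\Xi_{un}$ be the space of
unitary induction data built from discrete series, and $\pi(\xi)$ the representation induced
from $\xi \in \Xi_{un}$. Its commutant is a twisted group algebra of the analytic R-group
$\mf R_\xi$. The irreducible tempered representations are the
$\pi(\xi,\rho) = \Hom_{\mf R_\xi}(\rho,\pi(\xi))$, with $\xi$ taken up to association and $\rho$
an irreducible module of that algebra. Opdam and Solleveld \cite{OpSo2} proved
\begin{equation}\label{eq:Arthur}
EP (\pi(\xi,\rho),\pi(\xi,\rho')) = |\mf R_\xi|^{-1} \sum_{g \in \mf R_\xi}
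\det (1-g)_{T_\xi (\Xi_{un})} \, \mr{tr}_\rho (g) \, \overline{\mr{tr}_{\rho'}(g)} ,
\end{equation}
the homological form of Arthur's formula for the elliptic pairing \cite{Art}. Later
\cite[Theorems 2 and 3]{OpSo3} they refined this to
\begin{equation}\label{eq:OS}
\Ext^n (\pi(\xi,\rho),\pi(\xi,\rho')) \cong
\big( \Hom_\C (\rho',\rho) \otimes \wig^n E_\xi^* \big)^{\mf R_\xi} .
\end{equation}
Here $E_\xi$ is the vector space whose complexification is the quotient of
$T_\xi (\Xi_{un}) \otimes \C$ by the reflection group attached to $\xi$. There are no extensions
between representations coming from data that are not associate.

Both papers leave the non-tempered case open, and the second suggests that some kind of
Kazhdan--Lusztig polynomials will be needed. The computations that we know of concern special
families: generalized Steinberg representations \cite{Orl,Dat,CuSt}, certain constituents of
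representations induced from supercuspidals \cite{AdPr}, and recently one-K-type and Speh modules
\cite{Che,ChZh}. In this paper we remove the temperedness of one argument in \eqref{eq:OS}
completely. For $\pi$ irreducible and $\sigma$ irreducible tempered, let $m(\pi,\sigma) \in \Z$ be
the coefficient of $\sigma$ when $\pi$ is written as a combination of standard modules.

\begin{thmintro}\label{thm:1} (See Theorems \ref{thm:main} and \ref{thm:KL}.) \\
For every irreducible $\pi \in \mc C$ there are completely reducible tempered representations
$T_j (\pi)$ such that, for all tempered $\pi'$ of finite length,
\[
\Ext^n (\pi,\pi') \cong \bigoplus\nolimits_j \Ext^{n-j} (T_j (\pi),\pi') .
\]
The multiplicity of $\sigma$ in $\bigoplus_j T_j (\pi)$ is $|m(\pi,\sigma)|$, and its
distribution over the degrees $j$ is given by an inverse Kazhdan--Lusztig polynomial.
\end{thmintro}

Put $\rho_j (\pi,\xi) = \Hom (T_j (\pi),\pi(\xi))$, a projective representation of $\mf R_\xi$,
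and let $\chi_{\pi,\xi}$ be the character of $\sum_j (-1)^j \rho_j (\pi,\xi)$.

\begin{thmintro}\label{thm:2} (See Corollary \ref{cor:Arthur}.) \\
For all irreducible $\pi,\pi' \in \mc C$:
\begin{align}
\Ext^n (\pi,\pi(\xi,\rho')) & \cong \bigoplus\nolimits_j \big( \Hom_\C (\rho',\rho_j (\pi,\xi))
\otimes \wig^{n-j} E_\xi^* \big)^{\mf R_\xi} , \label{eq:newExt} \\
EP (\pi,\pi') & = \sum_\xi |\mf R_\xi|^{-1} \sum_{g \in \mf R_\xi} \det (1-g)_{T_\xi (\Xi_{un})}
\, \chi_{\pi,\xi}(g) \, \overline{\chi_{\pi',\xi}(g)} , \label{eq:newEP}
\end{align}
where $\xi$ runs over $\Xi_{un}$ modulo association.
\end{thmintro}

Passing to contragredients gives the Ext-groups with the tempered representation in the first
argument. As observed in \cite{OpSo2}, the Langlands classification alone yields an identity of
the shape \eqref{eq:newEP}. What we add is a description of its coefficients that is valid for all
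parameters, and the refinement \eqref{eq:newExt} to individual Ext-groups.

In the blocks that contain a discrete series representation, we can drop temperedness in both
arguments.

\begin{thmintro}\label{thm:3} (See Theorem \ref{thm:DS}.) \\
Fix the central character of a discrete series representation. The Yoneda algebra of the
irreducible representations with this central character is Koszul. For any two of them,
$\Ext^* (\pi,\pi')$ is concentrated in even degrees or in odd degrees, and
\[
\sum\nolimits_n \dim \Ext^n (\pi,\pi') = |EP(\pi,\pi')| =
\sum\nolimits_\delta |m(\pi,\delta) \, m(\pi',\delta)| ,
\]
where $\delta$ runs over the discrete series.
\end{thmintro}

In particular every such $\pi$ is elliptic, and no representation with this central character
is both irreducible and properly parabolically induced. The individual dimensions are the
coefficients of the inverse of a graded Cartan matrix, see Section \ref{sec:KL}. For the central
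character of the Steinberg representation this is contained in \cite{Orl,Dat,CuSt}.

The proofs take place in a graded Hecke algebra. Its completion at a central character carries
a hidden grading, found in type A in \cite{BrKl,Rou} and in general by Denomme \cite{Den}. We show
that this grading is positive by identifying it with the grading of an Ext-algebra of perverse
sheaves. The method is that of \cite{Lus2,ChGi,VaVa,Sau}, and its homological consequences were
studied by Kato \cite{Kat2}. To reach all parameters we use the exotic representations of Kato
\cite{Kat1} in the form given by Antor \cite{Ant}, in characteristic 2 and 3. Related gradings
occur in Ciubotaru's work on Jantzen filtrations \cite{Ciu2}. We then compute how the homological
duality of \cite{ScSt,Cha} shifts the grading. The shift exceeds the global dimension by the
Heckman--Opdam index of the central character, which vanishes for discrete series. Positivity
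bounds the degrees in a minimal resolution from below and duality bounds them from above. The new
point is that the two bounds coincide for all irreducible modules if the index is zero, and
for projective tempered modules whatever the index is.

We do not determine the individual Ext-groups between two non-tempered representations whose
central character supports no discrete series. Remark \ref{rem:limits} says what we obtain there.

\section{Preliminaries}

\subsection{Graded Hecke algebras}

Let $\mf a$ be a Euclidean space of dimension $r$ and $R \subset \mf a^*$ a reduced integral root
system, which need not span $\mf a^*$. Let $F$ be a basis, $R^+$ the set of positive roots, $W$
the Weyl group and $w_0$ its longest element. Let $k : R \to \R$ be any $W$-invariant function and
$S$ the algebra of complex polynomial functions on $\mf a$. The graded Hecke algebra $\mh H$ of
\cite{Lus1} is the subalgebra of $\mr{Frac}(S) \rtimes W$ generated by $S$ and the elements
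\begin{equation}\label{eq:N}
N_\alpha = \frac{k_\alpha}{\alpha} + \frac{\alpha - k_\alpha}{\alpha} s_\alpha \qquad (\alpha \in F).
\end{equation}
The $N_\alpha$ generate a group $\{ N_w \}$ isomorphic to $W$, which is an $S$-basis of $\mh H$.
The global dimension of $\mh H$ is $r$ \cite[Theorem 3.4]{Cha}. We also fix a finite group $\Gamma$
that acts orthogonally, not necessarily faithfully, on $\mf a$ and preserves $F$ and $k$. It acts on
$\mh H$.

For $P \subset F$ let $R_P$ and $W_P$ be the parabolic subsystem and subgroup. Put
$\mf a_P = \R P^\vee$ and $\mf a^P = P^\perp$, and let $S^P$ be the algebra of polynomial functions
on $\mf a^P$. The parabolic subalgebra of $\mh H$ is $\mh H^P = \mh H_P \otimes S^P$, where $\mh H_P$
is built from $R_P$ and $\mf a_P$.

For $\alpha \in R$ and $\mu \in \mf a$, let $o_\alpha (\mu) \in \{-1,0,1\}$ be the order of
vanishing of $(\alpha - k_\alpha)/\alpha$ at $\mu$. Then $o_{w\alpha}(w\mu) = o_\alpha (\mu)$. The
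\emph{index} of $\mu$ is
\[
\iota (\mu) = r - \sum\nolimits_{\alpha \in R} o_\alpha (\mu) =
r + \# \{ \alpha : \alpha (\mu) = 0 \} - \# \{ \alpha : \alpha (\mu) = k_\alpha \} .
\]
It is constant on $W \rtimes \Gamma$-orbits.

\subsection{Tempered modules}

We only consider finite dimensional modules whose $S$-weights lie in $\mf a$. Such a module is
tempered if all its weights lie in
\[
\mf a^- = \big\{ \sum\nolimits_{\alpha \in F} x_\alpha \alpha^\vee : x_\alpha \leq 0 \big\} .
\]
An irreducible $\mh H$-module is discrete series if its weights lie in the interior of $\mf a^-$ in
$\mf a$, which requires $|F| = r$.

\begin{thm}\label{thm:known}
\enuma{
\item If $\lambda$ is a weight of a discrete series module, then $\iota (\lambda) = 0$ and
$-\lambda \in W \lambda$.
\item If $\delta$ is discrete series and $\sigma$ is irreducible tempered, then
$\Ext^n_{\mh H} (\delta,\sigma) = 0$ for $n > 0$.
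\item If $\delta$ is a discrete series $\mh H_P$-module, then
$\mr{Ind}_{\mh H^P}^{\mh H} (\delta \otimes \C_0)$ is tempered. Every irreducible tempered
$\mh H$-module is a quotient of a module of this form.
}
\end{thm}
\noindent \emph{Proof.}
Part (a) consists of the basic properties of residual points \cite{HeOp},
\cite[Lemma 3.31 and Appendix A]{Opd}. Part (b) is \cite[Theorem 1.2]{Cha}, after applying the
anti-involution that fixes $S$ and the $N_\alpha$; see also \cite{OpSo1}.

(c) The weights of the induced module are the $w \mu$ with $\mu$ a weight of $\delta$ and
$w(P) \subset R^+$, so they lie in $\mf a^-$. Given $\sigma$, choose a minimal $P$ such that
$\sigma$ has a weight in $\mf a_P$. The weight spaces for $\mf a_P$ form an $\mh H^P$-submodule. Any
irreducible submodule of it is $\delta \otimes \C_0$, where $\delta$ is discrete series by the
minimality of $P$. Now use Frobenius reciprocity. $\qquad \Box$ \\[2mm]

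The automorphism $N_\alpha \mapsto -N_\alpha$, $x \mapsto -x$ $(x \in \mf a^*)$ of $\mh H$ negates all
weights. Hence Theorem \ref{thm:known} remains true with $-\mf a^-$ in place of $\mf a^-$.

\subsection{Reduction to graded Hecke algebras}

For a central character $c$, let $\mc C_c \subset \mc C$ be the category of finite length objects all
of whose irreducible subquotients have central character $c$.

\begin{thm}\label{thm:reduction}
There exist $\mf a, R, k, \Gamma$ as above, a $W \rtimes \Gamma$-orbit $\Lambda \subset \mf a$, and an
equivalence between $\mc C_c$ and a direct factor of the category of finite dimensional
$\mh H \rtimes \Gamma$-modules with weights in $\Lambda$. An object is tempered if and only if its
image is.
\end{thm}
\noindent \emph{Proof.}
For $\mc H$ these are Lusztig's reduction theorems \cite[\S 8--9]{Lus1}, in the form of
\cite[Chapter 2]{Sol1}. For $\mc G$ see \cite[Theorems B and C]{Sol2}. There a twisted group algebra
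appears. We regard it as a direct factor of the group algebra of a finite central extension
$\Gamma$. $\qquad \Box$ \\[2mm]

Suppose that an algebra is finite over a finitely generated central subalgebra. By the Artin--Rees
lemma, the Ext-groups of its finite dimensional modules can be computed as Yoneda Ext-groups among
finite dimensional modules with the same generalized central character. This applies to $\mc H$, to
$\mh H \rtimes \Gamma$, to the Bernstein blocks of $\mc G$ and to the algebras of the next section. So
our equivalences of categories preserve Ext-groups.

The Langlands classification holds for $\mc G$, for $\mc H$ and for $\mh H \rtimes \Gamma$, see
\cite{Ren,Eve} and \cite[\S 2.2]{Sol1}. A standard module is parabolically induced from an irreducible
module $\tau$, which is the twist of a tempered module by a real parameter $\nu$ in the open positive
chamber for that parabolic. It has a unique irreducible quotient, and the matrix of multiplicities of
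irreducible modules in standard modules is unitriangular. The standard modules with $\nu = 0$ are the
irreducible tempered modules.

\begin{lem}\label{lem:standard}
Let $M$ be a non-tempered standard module and $\pi'$ a tempered module of finite length. Then
$\Ext^n (M,\pi') = 0$ for all $n$.
\end{lem}
\noindent \emph{Proof.}
For Hecke algebras, $\Ext^n (M,\pi')$ equals $\Ext^n (\tau,\pi')$ over the parabolic subalgebra. The
real parts of the weights of $\tau$ have inner product $\| \nu \|^2 > 0$ with $\nu$. For the weights
of $\pi'$ this inner product is $\leq 0$. Hence $\tau$ and the restriction of $\pi'$ have no central
character in common. For $\mc G$ the same argument works, with second adjointness and Casselman's
criterion. $\qquad \Box$

\section{A positive grading}

\subsection{The graded algebra}

Let $\Lambda \subset \mf a$ be finite and $W$-stable. Put $S' = S[\alpha^{-1} : \alpha \in R]$ and
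\[
S_\Lambda = \bigoplus\nolimits_{\mu \in \Lambda} S e_\mu \; \subset \;
S'_\Lambda = \bigoplus\nolimits_{\mu \in \Lambda} S' e_\mu ,
\]
where the $e_\mu$ are orthogonal idempotents. The group $W$ acts by $w (f e_\mu) = w(f) e_{w \mu}$.
Define $c_\alpha = \sum_\mu \alpha^{o_\alpha (\mu)} e_\mu$, so that $w(c_\alpha) = c_{w \alpha}$. For
$\alpha \in F$ put
\[
\tau_\alpha = c_\alpha \Big( s_\alpha - \sum\nolimits_{\mu : \, o_\alpha (\mu) = -1} e_\mu \Big)
\in S'_\Lambda \rtimes W .
\]
Let $A$ be the algebra generated by $S_\Lambda$ and the $\tau_\alpha$. It acts faithfully on
$S_\Lambda$. For each $w \in W$ choose a reduced expression, and let $\tau_w$ be the corresponding
product.

Write $o(\mu) = \sum_{\alpha \in R^+} o_\alpha (\mu)$. We grade $S'_\Lambda \rtimes W$ by
\begin{equation}\label{eq:deg}
\deg (f w e_\mu) = 2 n + o(\mu) - o(w \mu) \qquad \text{for } f \in S' \text{ homogeneous of degree } n.
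\end{equation}
Then $\tau_\alpha e_\mu$ is homogeneous of degree $o_\alpha (\mu) + o_{-\alpha}(\mu)$. Hence $A$ is
graded, and $\tau_w e_\mu$ has degree
\[
d(w,\mu) = \sum\nolimits_{\alpha \in R^+, \, w \alpha \notin R^+}
\big( o_\alpha (\mu) + o_{-\alpha}(\mu) \big) .
\]
The next lemma is a version of the results of \cite{BrKl,Rou,Den}.

\begin{lem}\label{lem:PBW}
\enuma{
\item $A$ has a graded anti-involution $\bullet$ that fixes $S_\Lambda$ and the $\tau_\alpha$.
\item The $\tau_w$ form a basis of $A$ as a left and as a right $S_\Lambda$-module.
\item Finite dimensional $\mh H$-modules with weights in $\Lambda$ are the same as finite dimensional
$A$-modules on which $\mf a^*$ acts nilpotently. The generalized $\mu$-weight space of $V$ is $e_\mu V$.
}
\end{lem}
\noindent \emph{Proof.}
(a) Put $g = \prod_{\alpha \in R^+} c_\alpha$. The rules $f^\bullet = f$ for $f \in S'_\Lambda$ and
$w^\bullet = g w^{-1} g^{-1}$ define an anti-involution of $S'_\Lambda \rtimes W$. Since
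$s_\alpha^\bullet = c_\alpha c_{-\alpha}^{-1} s_\alpha$, it fixes $\tau_\alpha$. It sends
$\tau_\alpha e_\mu$ to $\tau_\alpha e_{s_\alpha \mu}$, which has the same degree.

(b) and (c) Let $\hat S_\Lambda$ be the completion of $S_\Lambda$ with respect to the degree. We identify
it with the completion of $S$ at $\Lambda$, via $x \mapsto \sum_\mu (x + x(\mu)) e_\mu$ for
$x \in \mf a^*$. The completion $\hat{\mh H} = \bigoplus_w \hat S_\Lambda N_w$ of $\mh H$ becomes a
subalgebra of $\hat S_\Lambda [\alpha^{-1} : \alpha \in R] \rtimes W$. By \eqref{eq:N}, up to a unit of
$\hat S e_\mu$, the element $e_\mu \tau_\alpha$ equals
\[
\begin{array}{ll}
e_\mu \big( N_\alpha - k_\alpha / (\alpha + \alpha(\mu)) \big) & \text{if } \alpha (\mu) \neq 0, \\
e_\mu (N_\alpha - 1) & \text{if } \alpha (\mu) = 0 \neq k_\alpha , \\
e_\mu N_\alpha & \text{if } \alpha (\mu) = 0 = k_\alpha .
\end{array}
\]
Thus $\tau_\alpha \in \hat S_\Lambda^\times N_\alpha + \hat S_\Lambda$, and the $\tau_w$ form a left
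$\hat S_\Lambda$-basis of $\hat{\mh H}$. They also form a left $S'_\Lambda$-basis of
$S'_\Lambda \rtimes W$. The coefficients of an element of $A$ therefore lie in
$\hat S_\Lambda \cap S'_\Lambda = S_\Lambda$. Applying $\bullet$ gives the statement about right bases.
Finally, $\hat{\mh H}$ is also the completion of $A$, which proves (c). $\qquad \Box$ \\[2mm]

The same construction for $R_P$ gives a graded subalgebra $A^P$, over which $A$ is free on both sides.
Lemma \ref{lem:PBW}.c is compatible with parabolic induction and restriction.

Graded modules will be finitely generated. We write $V \sft{a}_n = V_{n-a}$ and
$\dim_v V = \sum_n v^n \dim V_n$. Extensions of degree zero are denoted by $\ext^n$, so that
$\Ext^n (V,V') = \bigoplus_a \ext^n (V,V' \sft{a})$. If $V$ has finite dimension, then $V^\bullet$ is its
graded dual, made into a left module with $\bullet$. By Lemma \ref{lem:PBW}.b
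\begin{equation}\label{eq:Gram}
\dim_v e_\mu A e_\nu = (1-v^2)^{-r} \sum\nolimits_{w \nu = \mu} v^{d(w,\nu)} .
\end{equation}
As $A$ is finite over its central subalgebra $S^W$, graded modules have projective covers and satisfy the
Krull--Schmidt theorem. The simple graded modules are the irreducible $\mh H$-modules with weights in
$\Lambda$, each with a grading that is unique up to shift. We denote the projective cover of a simple graded
module $L$ by $Q_L$.

By \eqref{eq:deg} every graded module $V$ is the direct sum of the two submodules
$\bigoplus_{n \equiv o(\mu) + i} e_\mu V_n$, $i \in \Z/2\Z$. So every simple graded module has a
\emph{parity} $\mr{par}(L) \in \Z / 2\Z$, which satisfies $\mr{par}(L \sft{a}) = \mr{par}(L) + a$. Modules of
different parity have no extensions.

\subsection{Positivity}

We call a simple graded module $L$ \emph{balanced} if $\dim_v L$ is invariant under $v \mapsto v^{-1}$. In that
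case we say that $L \sft{a}$ has \emph{level} $a$. Let $\eta \in S$ be the sum of the positive roots.

\begin{thm}\label{thm:positive}
\enuma{
\item Every simple graded $A$-module has a balanced shift $L$. The maps
$\eta^n : e_\mu L_{-n} \to e_\mu L_n$ are bijective.
\item If $L$ is balanced, then all simple subquotients of $\ker (Q_L \to L)$ have positive level.
}
\end{thm}
\noindent \emph{Proof.}
The algebra $A$ is a product over the $W$-orbits in $\Lambda$. Each factor is a tensor product of a polynomial
ring and of the algebras for the irreducible components of $R$. Both statements pass to tensor products. So we
may assume that $R$ is irreducible and spans $\mf a^*$, and that $\Lambda = W \lambda$.

Let $\mathbf G \supset \mathbf B \supset T$ be the simply connected group over $\overline{\mh F}_p$ with root
system $R$, a Borel subgroup with roots $R^+$, and a maximal torus. We take $p = 3$ in type $G_2$ and $p = 2$
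otherwise. If $R$ has two root lengths, then $\mf g = \mr{Lie}(\mathbf G)$ has a submodule $\mf g_s$ whose
nonzero weights are the short roots, see \cite{His,Hog} and \cite[Introduction]{Ant}. Thus for each $W$-orbit
$O \subset R$ one of $\mf g, \mf g_s, \mf g / \mf g_s$ is a $\mathbf G$-module $U_O$ whose nonzero weights are
the elements of $O$, each with multiplicity one.

Let $G \subset \mathbf G$ be the Levi subgroup containing $T$ whose roots are those that vanish on $\lambda$. Its
Weyl group is the stabilizer $W_\lambda$. Let $U \subset \bigoplus_O U_O$ be the sum of the weight spaces
$(U_O)_\chi$ with $\chi (\lambda) = k_O$. It is $G$-stable. For $w \in W$ put $B_w = G \cap w \mathbf B w^{-1}$,
and let $U_w \subset U$ be the $B_w$-stable sum of the weight spaces for $w R^+$. For $\mu \in \Lambda$ choose $w$
with $w \mu = \lambda$ and put
\[
Y_\mu = G \times^{B_w} U_w .
\]
This smooth variety does not depend on the choice of $w$, and $p_\mu : Y_\mu \to U$ is projective. We use
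$\ell$-adic sheaves with $\ell \neq p$, and identify $\overline{\mh Q}_\ell$ with $\C$. Put
\[
\mc L_\mu = p_{\mu *} \overline{\mh Q}_\ell [\dim Y_\mu], \qquad
\mc L = \bigoplus\nolimits_\mu \mc L_\mu , \qquad E = \Ext^*_G (\mc L,\mc L) .
\]
We claim that $E \cong A$ as graded algebras.

First we compare dimensions. By \cite[Lemma 8.6.1]{ChGi}, $\Ext^n_G (\mc L_\nu,\mc L_\mu)$ is the equivariant
Borel--Moore homology of $Y_\mu \times_U Y_\nu$ in degree $\dim Y_\mu + \dim Y_\nu - n$. Let $w \mu = \lambda$. The
Bruhat decomposition of $G$ partitions $Y_\mu \times_U Y_\nu$ into the pieces
\[
Z_u = G \times^{B_w \cap B_{wu}} (U_w \cap U_{wu}) \qquad (u \in W, \; u \nu = \mu) .
\]
The equivariant homology of $Z_u$ is free of rank one over $S$, generated by the fundamental class. It lives in
even degrees, so the long exact sequences split. In $\dim Y_\mu + \dim Y_\nu - 2 \dim Z_u$ only the roots $\beta$
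in the symmetric difference of $w R^+$ and $w u R^+$ contribute. Such a root contributes $1$ through the fibres if
$\beta (\lambda) = k_\beta$, and $-1$ through the base if $\beta (\lambda) = 0$. The total is $d(u,\nu)$. By
\eqref{eq:Gram}, $\dim_v E = \dim_v A$.

Next we let $E$ act on $H^*_G (U,\mc L)$. We identify $H_G^* (Y_\mu)$ with $S e_\mu$, in such a way that
$\chi e_\mu$ is the Chern class of the line bundle given by the character $w \chi$ of $B_w$. Then
$H^*_G (U,\mc L) = S_\Lambda$. Since $\dim Y_\mu - o(\mu)$ is independent of $\mu$, the degrees of operators agree
with \eqref{eq:deg}. Cup products show that the image of $E$ contains $S_\Lambda$. To see that it contains
$\tau_\alpha e_\mu$, write $s = s_\alpha$ and $U' = U_w \cap U_{ws}$.

If $\alpha (\mu) \neq 0$, then $B_w = B_{ws}$. Restrict from $Y_\mu$ to $G \times^{B_w} U'$, and push forward to
$Y_{s \mu}$. The push-forward is multiplication by the Euler class of $U_{ws} / U'$, and the change of coordinates
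is $s$. The resulting operator is $\alpha^{o_\alpha (s \mu)} s e_\mu = \tau_\alpha e_\mu$.

If $\alpha (\mu) = 0$, then $U'$ is stable under the minimal parabolic subgroup $B'$ of $G$ generated by $B_w$ and
$B_{ws}$. Restrict to $G \times^{B_w} U'$, push forward and pull back along the $\mh P^1$-bundle over
$G \times^{B'} U'$, and push forward to $Y_\mu$. The middle steps give $\alpha^{-1}(s-1)$. The last step is the
identity if $k_\alpha \neq 0$, and multiplication by $\alpha$ if $k_\alpha = 0$. We obtain $\tau_\alpha e_\mu$ in the
first case and $\tau_\alpha e_\mu - e_\mu$ in the second.

All these operators are given by proper correspondences over $U$, so they come from $E$. The image of $E$ thus
contains $A$, and the equality of graded dimensions proves the claim.

By the decomposition theorem \cite{BBD,BeLu}, $\mc L = \bigoplus_x \mr{IC}_x \otimes L_x$, with distinct simple
equivariant perverse sheaves $\mr{IC}_x$ and nonzero graded vector spaces $L_x$. The group
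$\Ext_G^n (\mr{IC}_x,\mr{IC}_y)$ vanishes for $n < 0$, and for $n = 0$ it is $\C$ or $0$ according as $x = y$ or not.
Hence the simple graded $E$-modules are the shifts of the $L_x$, and
\[
Q_{L_x} = \bigoplus\nolimits_y L_y \otimes \Ext^*_G (\mr{IC}_x,\mr{IC}_y) .
\]
The class $-\eta e_\mu$ is ample relative to $p_\mu$. The relative hard Lefschetz theorem \cite{BBD} says that
$\eta^n : e_\mu (L_x)_{-n} \to e_\mu (L_x)_n$ is bijective. So $L_x$ is balanced, and both (a) and (b) follow.
$\qquad \Box$ \\[2mm]

Let the top (the maximal semisimple quotient) of a graded module have levels $\geq a$. By Theorem
\ref{thm:positive}.b, the top of the $n$-th term of its minimal projective resolution has levels $\geq a + n$. In
particular, for balanced $L$ and $L'$,
\begin{equation}\label{eq:lower}
\ext^n (L,L' \sft{a}) = 0 \quad \text{if } a < n .
\end{equation}

From now on $\Lambda$ is a single $W \rtimes \Gamma$-orbit, with index $\iota$. We put $\tilde A = A \rtimes \Gamma$,
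with $\Gamma$ in degree zero. Lemma \ref{lem:PBW}.c extends to $\tilde A$ and $\mh H \rtimes \Gamma$. A simple graded
$\tilde A$-module restricts to a direct sum of $\Gamma$-conjugates of one simple graded $A$-module, so it has a level
and a parity. Since $\ext_{\tilde A}^n = (\ext_A^n)^\Gamma$, \eqref{eq:lower} holds for $\tilde A$. The case $n = 1$
implies Theorem \ref{thm:positive}.b for $\tilde A$. It also shows that a finite dimensional graded module is
semisimple if all its composition factors have the same level.

\section{Duality and Koszulity}

All simple graded $A$-modules have projective dimension $\leq r$, because this holds for $\mh H$. Hence the same is
true for all graded $A$-modules. We say that a nonzero graded module $V$ has \emph{grade} $p$ if
$\Ext_A^n (V,A) = 0$ for $n \neq p$. In that case we put
\[
V^\vee = \Ext^p_A (V,A),
\]
regarded as a left module via $\bullet$. The minimal projective resolution $Q_*$ of $V$ then has length $p$, and
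$Q_{p-*}^\vee$ is the minimal projective resolution of $V^\vee$. In particular $V^{\vee \vee} \cong V$. For
projective modules we have $(Q_L \sft{a})^\vee \cong Q_{L^\bullet} \sft{-a}$, and $L^\bullet$ is balanced if $L$ is.

\begin{lem}\label{lem:squeeze}
Let $V$ have grade $p$. Suppose that the top of $V$ has level $0$ and that the top of $V^\vee$ has level $-s$. Then all
levels in the top of $Q_n$ lie between $n$ and $n + s - p$. In particular $s \geq p$.
\end{lem}
\noindent \emph{Proof.}
The lower bound was noted before \eqref{eq:lower}. For the resolution of $V^\vee$, it says that the top of $Q_n^\vee$
has levels $\geq -s + p - n$. $\qquad \Box$ \\[2mm]

Without the grading, the following duality is known from \cite{ScSt,Cha}.

\begin{lem}\label{lem:duality}
Every nonzero finite dimensional graded $A$-module $V$ has grade $r$, and
\[
\dim_v e_{w_0 \mu} V^\vee = v^{-r-\iota} \dim_{v^{-1}} e_\mu V .
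\]
If $L$ is simple and balanced, then $L^\vee$ is simple of level $-r-\iota$.
\end{lem}
\noindent \emph{Proof.}
Define $t : A \to S_\Lambda$ by $t (\sum_w f_w \tau_w) = f_{w_0}$. In $S'_\Lambda \rtimes W$ we have
\[
\tau_w \in \Big( \prod\nolimits_{\alpha \in R^+ \setminus w R^+} c_\alpha \Big) w +
\sum\nolimits_{u < w} S'_\Lambda u .
\]
Hence $t(a)$ is the coefficient of $w_0$ in $a$, divided by $\prod_{\alpha \in R^+} c_\alpha$. It follows that
$t(f a f') = f \, t(a) \, w_0 (f')$ for $f,f' \in S_\Lambda$. It also follows that, if
$\ell (u) + \ell (w) \leq \ell (w_0)$, then $t (\tau_u \tau_w)$ is $1$ for $uw = w_0$ and $0$ otherwise. The map $t$
lowers degrees by $d(w_0,\mu) = r - \iota$.

Consider the homomorphism of graded left $A$-modules
\[
A \to \Hom_{S_\Lambda} (A,S_\Lambda) \sft{r - \iota} , \qquad b \mapsto (a \mapsto t(ab)) .
\]
It is right $S_\Lambda$-linear up to the twist by $w_0$. Its matrix $(t(\tau_u \tau_w))$ is unitriangular for a suitable
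ordering of the rows and columns, so it is bijective. As $A$ is free over $S_\Lambda$, we obtain
\[
\Ext^n_A (V,A) e_{w_0 \mu} \cong \Ext_S^n (e_\mu V,S) \sft{r - \iota} .
\]
By the Koszul complex, $\Ext_S^n (\C,S)$ is zero for $n \neq r$ and is $\C \sft{-2r}$ for $n = r$. This proves the formula.
The functor $V \mapsto V^\vee$ is an exact duality on finite dimensional graded modules, so it preserves simplicity.
$\qquad \Box$

\begin{thm}\label{thm:Koszul}
We have $\iota \geq 0$. Let $L,L'$ be balanced simple $\tilde A$-modules. If $\ext^n (L,L' \sft{a}) \neq 0$, then
\[
n \leq a \leq n + \iota \qquad \text{and} \qquad a \equiv \mr{par}(L) + \mr{par}(L') \pmod 2 .
\]
For each $L$ the value $a = n + \iota$ occurs with $n = r$ and some $L'$. Thus the basic graded algebra of $\tilde A$ is
Koszul if and only if $\iota = 0$.
\end{thm}
\noindent \emph{Proof.}
For $A$, apply Lemma \ref{lem:squeeze} with $p = r$ and $s = r + \iota$. The last term of the minimal resolution of $L$ is
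dual to the projective cover of $L^\vee$, so its top has level $r + \iota$. The congruence holds because modules of different
parity have no extensions. For $\tilde A$, use $\ext_{\tilde A}^n = (\ext_A^n)^\Gamma$ and Frobenius reciprocity.

By Theorem \ref{thm:positive}.b the basic algebra is nonnegatively graded and semisimple in degree zero. For such an algebra,
Koszulity means that only $a = n$ occurs \cite[Proposition 2.1.3]{BGS}. $\qquad \Box$ \\[2mm]

The inequality $\iota \geq 0$ is due to Heckman and Opdam \cite{HeOp}.

\section{The tempered part of an irreducible module}

For $\ep = \pm$, let $A_\ep$ be the quotient of $A$ by the ideal generated by the $e_\mu$ with $\mu \notin \ep \mf a^-$. We call
its modules $\ep$-tempered, and we define $\ep$-discrete series likewise. Thus $+$-tempered means tempered. For a balanced simple
$A_\ep$-module $\sigma$, let $Q^\ep_\sigma$ be its projective cover as an $A_\ep$-module.

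For $P \subset F$, let $A_P$ be the algebra associated with $R_P$, $\mf a_P$ and $\Lambda \cap \mf a_P$. Then $A_P \otimes S^P$ is a
direct factor of $A^P$. We define
\[
X_P^\ep = \bigoplus\nolimits_\delta A \otimes_{A^P} (\delta \otimes S^P) ,
\]
where $\delta$ runs over the balanced $\ep$-discrete series modules of $A_P$.

\begin{lem}\label{lem:X}
\enuma{
\item $X_P^\ep$ is a projective $A_\ep$-module. Every $Q_\sigma^\ep$ is, up to shift, a direct summand of some $X_P^\ep$.
\item $\Ext_A^n (A_\ep,V) = 0$ for $n > 0$ and every finite dimensional $\ep$-tempered $V$.
\item Write $X_P^\ep \cong \bigoplus_i Q^\ep_{\sigma_i} \sft{a_i}$. Then $\sum_i a_i = 0$.
\item If $X_P^+ \neq 0$, then it has grade $|P|$, and $(X_P^+)^\vee \cong X_P^- \sft{-|P|}$.
}
\end{lem}
\noindent \emph{Proof.}
(a) and (b) The weights of $X_P^\ep$ are those of the modules $A \otimes_{A^P} (\delta \otimes \C_0)$. So $X_P^\ep$ is an
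$A_\ep$-module, by Theorem \ref{thm:known}.c. For $V$ as in (b), put $V_P = \sum_{\mu \in \Lambda \cap \mf a_P} e_\mu V$. This is an
$\ep$-tempered $A_P$-module, and by adjunction
\begin{equation}\label{eq:Frob}
\Ext^n_A (X_P^\ep,V) \cong \bigoplus\nolimits_\delta \Ext^n_{A_P} (\delta,V_P) .
\end{equation}
This vanishes for $n > 0$, by Theorem \ref{thm:known}.b. Since $\Ext^1_{A_\ep}$ embeds in $\Ext^1_A$, the module $X_P^\ep$ is projective
over $A_\ep$. By Theorem \ref{thm:known}.c every $\sigma$ is, up to shift, a quotient of some $X_P^\ep$. This proves (a). Part (b)
follows, because $A_\ep$ is a direct sum of shifts of the $Q_\sigma^\ep$.

(c) By \eqref{eq:Frob} and Theorem \ref{thm:known}.b,
\[
\sum\nolimits_i v^{-a_i} = \sum\nolimits_\sigma \dim_v \Hom_A (X_P^\ep,\sigma) =
\sum\nolimits_{\sigma,\delta,a} v^a \, [\sigma_P : \delta \sft{a}] .
\]
The duality $\bullet$ preserves weights, so it permutes the balanced modules $\sigma$ and also the balanced modules $\delta$. Moreover
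$[\sigma_P : \delta \sft{a}] = [(\sigma^\bullet)_P : \delta^\bullet \sft{-a}]$. So the sum is invariant under $v \mapsto v^{-1}$.

(d) Tensor a projective resolution of $\delta$ with $S^P$ and induce it to $A$. Since $A$ is free over $A^P$ on both sides, we find that
$A \otimes_{A^P} (\delta \otimes S^P)$ has grade $|P|$ and that its dual is $A \otimes_{A^P} (\delta^\vee \otimes S^P)$. By Theorem
\ref{thm:known}.a, the weights of $\delta$ have index zero for $R_P$ and $\mf a_P$. So by Lemma \ref{lem:duality},
$\delta^\vee \sft{|P|}$ is balanced. Its weights are the images of the weights of $\delta$ under the longest element of $W_P$, which
exchanges the cones $\pm \mf a^- \cap \mf a_P$. Hence $\delta \mapsto \delta^\vee \sft{|P|}$ is a bijection from the balanced
$+$-discrete series to the balanced $-$-discrete series. $\qquad \Box$ \\[2mm]

The next result holds whatever the index of $\Lambda$ is.

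\begin{thm}\label{thm:linear}
Let $\sigma$ and $L$ be balanced simple $A$-modules, with $\sigma$ tempered. Then $\ext_A^n (Q_\sigma^+, L \sft{a}) = 0$ unless $a = n$.
\end{thm}
\noindent \emph{Proof.}
Choose $P$ such that $\sigma$ is one of the $\sigma_i$ in $X_P^+ \cong \bigoplus_i Q^+_{\sigma_i} \sft{a_i}$. Each $Q^+_{\sigma_i}$ has
grade $|P|$ and its dual is indecomposable. By Lemma \ref{lem:X}.d and the Krull--Schmidt theorem,
$(Q_{\sigma_i}^+)^\vee \cong Q^-_{\sigma'_i} \sft{-s_i}$ for certain $\sigma'_i$ and $s_i \in \Z$, and
\[
X_P^- \cong \bigoplus\nolimits_i Q^-_{\sigma'_i} \sft{|P| - s_i - a_i} .
\]
Applying Lemma \ref{lem:X}.c to both $X_P^+$ and $X_P^-$ gives $\sum_i (s_i - |P|) = 0$. By Lemma \ref{lem:squeeze}, $s_i \geq |P|$ for all
$i$. Hence $s_i = |P|$ for all $i$, and the two bounds in Lemma \ref{lem:squeeze} coincide. $\qquad \Box$ \\[2mm]

Put $\tilde A_+ = A_+ \rtimes \Gamma$. For a finite dimensional $\mh H \rtimes \Gamma$-module $V$ with weights in $\Lambda$, we define
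\[
\mh T (V) = \tilde A_+ \otimes^{\mr L}_{\tilde A} V , \qquad T_j (V) = \mr{Tor}_j^{\tilde A} (\tilde A_+,V) = \mr{Tor}_j^A (A_+,V) .
\]
The $T_j (V)$ are finite dimensional tempered modules, and they vanish for $j > r$. They are graded if $V$ is. For every tempered $\pi'$,
adjunction gives
\begin{equation}\label{eq:adj}
\mr{RHom}_{\tilde A} (V,\pi') \cong \mr{RHom}_{\tilde A_+} (\mh T (V),\pi') .
\end{equation}
As $A_+$-modules, $T_j (V)^\bullet \cong \Ext^j_A (A_+,V^\bullet)$. So Lemma \ref{lem:X}.b shows that $\mh T(V) = V$ if $V$ is tempered.
By \eqref{eq:adj}, finite dimensional tempered modules have the same Ext-groups over $\tilde A_+$ as over $\tilde A$. This recovers the
comparison theorems of \cite{Mey,OpSo1} in our setting.

\begin{thm}\label{thm:split}
Let $L$ be a balanced simple $\tilde A$-module. Then $T_j (L)$ is semisimple of level $j$ and of parity $\mr{par}(L)$. In the derived
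category of graded $\tilde A_+$-modules,
\[
\mh T (L) \cong \bigoplus\nolimits_j T_j (L) [j] .
\]
\end{thm}
\noindent \emph{Proof.}
Levels can be computed after restriction to $A$. Since $Q_\sigma^+$ is a direct summand of a shift of $A_+$,
\[
[T_j (L)^\bullet : \sigma \sft{-a}] = \dim \ext^0 \big( Q_\sigma^+ \sft{-a}, \Ext_A^j (A_+,L^\bullet) \big)
= \dim \ext_A^j (Q_\sigma^+, L^\bullet \sft{a}) .
\]
By Theorem \ref{thm:linear} this is zero unless $a = j$. So all composition factors of $T_j (L)$ have level $j$, and $T_j (L)$ is semisimple.
It is a subquotient of a term of the minimal projective resolution of $L$, so it has the parity of $L$.

Suppose by descending induction that the truncation of $\mh T(L)$ to homological degrees $> i$ is the direct sum of its shifted homology
modules. The obstruction to splitting off $T_i (L)[i]$ lies in
\[
\bigoplus\nolimits_{j > i} \ext^{j-i+1}_{\tilde A_+} (T_i (L),T_j (L)) = \bigoplus\nolimits_{j > i} \ext^{j-i+1}_{\tilde A} (T_i (L),T_j (L)) .
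\]
The levels of the two arguments differ by $j - i$, so these groups vanish by \eqref{eq:lower}. $\qquad \Box$

\begin{lem}\label{lem:index}
\enuma{
\item Suppose that some irreducible tempered $\tilde A$-module $\delta$ satisfies $\Ext^1 (\delta,\sigma) = 0$ for all irreducible tempered
$\sigma$. Then $\iota = 0$.
\item If $\iota = 0$, then $\Ext^n (\sigma,\sigma') = 0$ for $n > 0$ and all irreducible tempered $\tilde A$-modules $\sigma,\sigma'$.
}
\end{lem}
\noindent \emph{Proof.}
By Frobenius reciprocity and restriction to $A$, we may assume that $\Gamma = 1$.

(a) The hypothesis says that $\delta = Q_\delta^+$. So up to shift $\delta$ is a direct summand of some $X_P^+$, and it has grade $|P|$. By Lemma
\ref{lem:duality}, $|P| = r$. Hence $\delta$ is discrete series, and Theorem \ref{thm:known}.a applies.

(b) By Theorem \ref{thm:known}.b and c it suffices to show that $X_P^+ \neq 0$ implies $|P| = r$. Let $\lambda \in \Lambda \cap \mf a_P$ be a weight
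of a discrete series $\mh H_P$-module. By Theorem \ref{thm:known}.a, $\sum_{\alpha \in R_P} o_\alpha (\lambda) = |P|$, and $w \lambda = -\lambda$
for some $w \in W_P$.

The set $R \setminus R_P$ is the disjoint union of the sets $R' \setminus R_P$, where $R'$ runs over the parabolic subsystems of rank $|P| + 1$ that
contain $R_P$. The index of $\lambda$ for $R'$, in the span of $R'^\vee$, is nonnegative by Theorem \ref{thm:Koszul}. This means that
$\sum_{\alpha \in R' \setminus R_P} o_\alpha (\lambda) \leq 1$. This sum is even, because $\alpha \mapsto -w \alpha$ preserves $o_\alpha (\lambda)$ and
maps the positive roots in $R' \setminus R_P$ bijectively to the negative ones. So the sum is $\leq 0$, and therefore $0 = \iota \geq r - |P|$.
$\qquad \Box$

\section{The Arthur formula}

We return to the category $\mc C$. Theorem \ref{thm:reduction} and Lemma \ref{lem:PBW} identify $\mc C_c$ with a direct factor of the category of
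finite dimensional $\tilde A$-modules on which $\mf a^*$ acts nilpotently. The functors $T_j$ preserve this factor, so they are defined on $\mc C_c$.
We give every irreducible representation its balanced grading.

\begin{thm}\label{thm:main}
Let $\pi \in \mc C$ be irreducible.
\enuma{
\item The $T_j (\pi)$ are completely reducible and tempered, and almost all of them are zero. For tempered $\pi'$ of finite length there are
isomorphisms, natural in $\pi'$,
\[
\Ext^n (\pi,\pi') \cong \bigoplus\nolimits_j \Ext^{n-j} (T_j (\pi),\pi') .
\]
\item Let $\sigma$ be irreducible and tempered. It can only occur in $T_j (\pi)$ if $j \equiv \mr{par}(\pi) + \mr{par}(\sigma) \pmod 2$, and
\[
\sum\nolimits_j (-1)^j [T_j (\pi) : \sigma] = m(\pi,\sigma), \qquad \sum\nolimits_j [T_j (\pi) : \sigma] = |m(\pi,\sigma)| .
\]
}
\end{thm}
\noindent \emph{Proof.}
Let $c$ be the central character of $\pi$. We may assume that $\pi' \in \mc C_c$. Part (a) follows from \eqref{eq:adj} and Theorem \ref{thm:split}, by
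forgetting the grading. The congruence in (b) says that $\sigma \sft{j}$ has the parity of $\pi$, which is also part of Theorem \ref{thm:split}.

The map $V \mapsto \sum_j (-1)^j T_j (V)$ is an endomorphism of the Grothendieck group of $\mc C_c$ that fixes all tempered representations. Let
$M \in \mc C_c$ be a non-tempered standard module. Suppose that $\mh T (M) \neq 0$, and take $j$ minimal with $T_j (M) \neq 0$. By \eqref{eq:adj},
$\Ext^j (M,\sigma) = \Hom (T_j (M),\sigma)$ is nonzero for some irreducible tempered $\sigma$, which contradicts Lemma \ref{lem:standard}. So
$\mh T (M) = 0$. Applying our endomorphism to the expansion of $\pi$ in standard modules gives the first formula. The second follows from the first and
the congruence. $\qquad \Box$

\begin{cor}\label{cor:Arthur}
The formulas \eqref{eq:newExt} and \eqref{eq:newEP} hold for all irreducible $\pi,\pi' \in \mc C$.
\end{cor}
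\noindent \emph{Proof.}
The multiplicity of $\rho$ in $\rho_j (\pi,\xi)$ is that of $\pi (\xi,\rho)$ in $T_j (\pi)$. Hence \eqref{eq:newExt} follows from Theorem
\ref{thm:main}.a and \eqref{eq:OS}.

Properly induced representations lie in the radical of $EP$, and $EP$ vanishes identically if the centre of $\mc G$ is not compact or the root datum of
$\mc H$ is not semisimple \cite[Lemma III.4.18]{ScSt}, \cite[Proposition 3.4 and Theorem 3.5]{OpSo1}. So all non-tempered standard modules lie in the
radical, and
\begin{equation}\label{eq:EPm}
EP (\pi,\pi') = \sum\nolimits_{\sigma,\sigma'} m(\pi,\sigma) \, m(\pi',\sigma') \, EP (\sigma,\sigma') .
\end{equation}
By Theorem \ref{thm:main}.b, $\chi_{\pi,\xi} = \sum_\rho m(\pi,\pi(\xi,\rho)) \, \mr{tr}_\rho$. Now insert \eqref{eq:Arthur} in \eqref{eq:EPm}.
$\qquad \Box$

\begin{thm}\label{thm:DS}
Suppose that $\mc C_c$ contains a discrete series representation, and let $\pi,\pi'$ run over the irreducible objects of $\mc C_c$.
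\enuma{
\item The algebra $\bigoplus_{n,\pi,\pi'} \Ext^n (\pi,\pi')$ is Koszul. In particular it is generated in degrees $0$ and $1$.
\item $\Ext^n (\pi,\pi') = 0$ unless $n \equiv \mr{par}(\pi) + \mr{par}(\pi') \pmod 2$, and
\[
\sum\nolimits_n \dim \Ext^n (\pi,\pi') = |EP (\pi,\pi')| = \sum\nolimits_\delta |m(\pi,\delta) \, m(\pi',\delta)| ,
\]
where $\delta$ runs over the discrete series in $\mc C_c$.
\item $EP (\pi,\pi) \geq 1$. Every properly parabolically induced representation in $\mc C_c$ is reducible.
}
\end{thm}
\noindent \emph{Proof.}
The representation $\pi (\xi,\rho)$ is discrete series if and only if $E_\xi = 0$. By \eqref{eq:OS} this happens if and only if
$\Ext^1 (\pi(\xi,\rho),\sigma) = 0$ for all irreducible tempered $\sigma$. So Lemma \ref{lem:index}.a gives $\iota = 0$. Then Lemma \ref{lem:index}.b shows
that all irreducible tempered objects of $\mc C_c$ are discrete series, and that they are orthonormal for $EP$.

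By Theorem \ref{thm:Koszul} the basic algebra of $\tilde A$ is Koszul. Hence so is its Yoneda algebra \cite[\S 2.10]{BGS}, and (a) follows. The same theorem
gives $\Ext^n (\pi,\pi') = \ext^n (\pi,\pi' \sft{n})$ and the parity condition in (b), and hence the first equality. By \eqref{eq:EPm},
$EP (\pi,\pi') = \sum_\delta m(\pi,\delta) m(\pi',\delta)$. By Theorem \ref{thm:main}.b all nonzero terms of this sum have the sign
$(-1)^{\mr{par}(\pi) + \mr{par}(\pi')}$. This proves (b).

Finally $EP (\pi,\pi) = \sum_n \dim \Ext^n (\pi,\pi) \geq 1$, whereas properly induced representations lie in the radical of $EP$. $\qquad \Box$

\section{Kazhdan--Lusztig polynomials}
\label{sec:KL}

It remains to determine the degrees $j$ in Theorem \ref{thm:main} and the degrees $n$ in Theorem \ref{thm:DS}. Let $L_x$ run over the balanced simple
$\tilde A$-modules. The Grothendieck group $K$ of finite dimensional graded $\tilde A$-modules is free over $\Z [v,v^{-1}]$ with basis $[L_x]$, where $v$ acts as
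$\sft{1}$. It has a bar involution, which inverts $v$ and fixes the $[L_x]$.

Let $M_x$ be the standard module of $\mh H \rtimes \Gamma$ with quotient $L_x$. It is induced from an irreducible module of $A^P \rtimes \Gamma'$ for some
$P \subset F$ and $\Gamma' \subset \Gamma$, so it admits a grading. We normalize this so that $M_x \to L_x$ has degree zero, and write
\[
[M_x] = \sum\nolimits_y p_{xy}(v) [L_y] , \qquad [L_x] = \sum\nolimits_y q_{xy}(v) [M_y] .
\]
We also put
\[
\Omega_{xy}(v) = \sum\nolimits_{n,a} (-1)^n v^a \dim \ext^n (L_x,L_y \sft{a}) .
\]

\begin{thm}\label{thm:KL}
\enuma{
\item The matrix $(p_{xy})$ is unitriangular, with off-diagonal entries in $v \Z_{\geq 0}[v]$. The class $[L_x]$ is the unique bar-invariant element of
$[M_x] + \sum_y v \Z [v] \, [M_y]$.
\item If $L_y$ is tempered, then $q_{xy}(v) = \sum_j (-v)^j \, [T_j (L_x) : L_y]$, where the multiplicities are those of ungraded modules.
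\item $\Omega$ is the inverse of the graded Cartan matrix of $\tilde A$, and $\Omega_{xy}(1) = EP (L_x,L_y)$. If $\iota = 0$, then
$\Omega_{xy}(-v) = \sum_n v^n \dim \Ext^n (L_x,L_y)$.
}
\end{thm}
\noindent \emph{Proof.}
(a) The module $M_x$ has simple top, so it is a quotient of $Q_{L_x}$. Theorem \ref{thm:positive}.b gives $p_{xy} \in v \Z_{\geq 0}[v]$ for $x \neq y$, and
triangularity follows from the case $v = 1$. Hence $q_{xy} \in v \Z [v]$ for $x \neq y$. For uniqueness, note that $\sum_y v \Z[v] [M_y] = \sum_y v \Z[v] [L_y]$
contains no nonzero bar-invariant element.

(b) Apply $V \mapsto \sum_j (-1)^j [T_j (V)]$ to $[L_x] = \sum_y q_{xy} [M_y]$. As in the proof of Theorem \ref{thm:main}, it kills the non-tempered $M_y$ and fixes
the tempered ones. By Theorem \ref{thm:split}, $T_j (L_x)$ has level $j$.

(c) The minimal projective resolution of $L_x$ gives $[L_x] = \sum_y \Omega_{xy} [Q_{L_y}]$. The last claim follows from Theorem \ref{thm:Koszul}.
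$\qquad \Box$ \\[2mm]

Part (a) is the usual characterization of a Kazhdan--Lusztig basis. For parameters of geometric origin, the numbers $p_{xy}(1)$ are those of the $p$-adic
Kazhdan--Lusztig theorems \cite{Lus2,ChGi,Sol3}.

When $\Gamma = 1$ and $k$ has no zeros, all these polynomials can be computed from weights. Put $\ch V = \sum_\mu \dim_v (e_\mu V) \, \mu$. In this case the ungraded
weight characters of the irreducible $\mh H$-modules are linearly independent, see \cite{EvMi,BaCi} and \cite[Section 3]{Mac}. It follows that $\mr{ch}$ is injective
on $K$: divide a relation by a power of $v - 1$ and then put $v = 1$.

By Theorem \ref{thm:positive}.a, $\ch L_x$ can be read off from the ungraded $\mh H$-module. Each Jordan block of size $n$ of $\eta$ on the generalized $\mu$-weight space
contributes $(v^{n-1} + v^{n-3} + \cdots + v^{1-n}) \mu$. In particular the bar involution acts on characters by $v \mapsto v^{-1}$. Suppose that $M_x$ is induced from
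the balanced simple $A^P$-module $\tau$. The weights of $\tau$ occur in $M_x$ only inside $1 \otimes \tau$ \cite{Eve}, \cite[Section 2.1]{Mac}. So $A \otimes_{A^P} \tau$
has a balanced top, and by Lemma \ref{lem:PBW}.b
\begin{equation}\label{eq:shuffle}
\ch M_x = \sum\nolimits_{w : \, w(P) \subset R^+} \sum\nolimits_\mu v^{d(w,\mu)} \dim_v (e_\mu \tau) \; w \mu .
\end{equation}
Thus Theorem \ref{thm:KL}.a computes the $q_{xy}$ and the $\ch L_x$ from the tempered modules of the parabolic subalgebras. For equal parameters, compare the algorithm of
Lusztig as described in \cite{Ciu1}.

\begin{cor}\label{cor:Omega}
Assume that $\Gamma = 1$ and that $k$ has no zeros. Let $C$ be the matrix with entries $C_{\mu x} = \dim_v e_\mu L_x$. Then $\Omega$ is the unique invertible matrix over
$\mh Q (v)$ such that
\[
\big( C \, \Omega^{-1} C^{\mr t} \big)_{\mu \nu} = (1-v^2)^{-r} \sum\nolimits_{w \nu = \mu} v^{d(w,\nu)} \qquad (\mu,\nu \in \Lambda) .
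\]
\end{cor}
\noindent \emph{Proof.}
Since $C_{\mu x}$ is invariant under $v \mapsto v^{-1}$, we have $[A e_\mu] = \sum_x C_{\mu x} [Q_{L_x}]$. By Theorem \ref{thm:KL}.c the left hand side is therefore
$\dim_v e_\nu A e_\mu$. By Lemma \ref{lem:PBW}.a and \eqref{eq:Gram} this equals the right hand side. The solution is unique because the columns of $C$ are linearly
independent. $\qquad \Box$ \\[2mm]

As an example, take $R$ of type $G_2$ and $k = 1$, with long simple root $\alpha$ and short simple root $\beta$. Write weights as $(\alpha(\mu),\beta(\mu))$. The orbit of
$(1,0)$ has index zero. It supports two discrete series modules, with
\[
\ch \delta = (v + v^{-1}) \cdot (-1,0) + (1,-1), \qquad \ch \delta' = (1,-1) ,
\]
and three other irreducible modules $\pi_0,\pi_1,\pi_2$, compare \cite{Ciu1}. From \eqref{eq:shuffle} and Theorem \ref{thm:KL}.a one finds
\begin{gather*}
M_2 = \pi_2 + v \delta + v \delta' , \qquad M_1 = \pi_1 + v \pi_2 + v^2 \delta , \\
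M_0 = \pi_0 + v^2 \pi_1 + (v + v^3) \pi_2 + v^4 \delta + v^2 \delta' .
\end{gather*}
Hence the only nonzero $T_j (\pi_i)$ are $T_1 (\pi_2) = \delta \oplus \delta'$, $T_2 (\pi_1) = \delta'$ and $T_2 (\pi_0) = \delta$. Theorem \ref{thm:DS}.b now gives all higher
Ext-groups. There is a one-dimensional $\Ext^1$, in both directions, between $\pi_2$ and each of the other four modules. There is a one-dimensional $\Ext^2$ for the pairs
$\{\pi_0,\delta\}$, $\{\pi_1,\delta'\}$ and $(\pi_2,\pi_2)$. All the others vanish.

\begin{rem}\label{rem:limits}
Suppose that $\iota > 0$ and that neither $L_x$ nor $L_y$ is tempered. Then we know $\Omega_{xy}$ and the sharp bounds of Theorem \ref{thm:Koszul}, but we have no formula for the
individual Ext-groups. For $\iota > 0$ cancellation does occur in $\Omega$. For instance, take $\Lambda = \{0\}$, $k \neq 0$ and the root system of $\mf{gl}_3$. Then $A$ is a matrix
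algebra over $S^W$, whose generators have degrees $2,4,6$. The unique balanced simple module $L$ has both $\ext^1 (L,L \sft{6})$ and $\ext^2 (L,L \sft{6})$ nonzero. So the last claim
of Theorem \ref{thm:KL}.c does not extend to arbitrary central characters.
\end{rem}

\end{document}
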